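# A complete characterization of fairness for finite two-party functionalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite two-party functionalities can be securely computed with complete fairness. The question goes back to Gordon, Hazay, Katz and Lindell (2008), and a full answer was known when both parties receive the same single bit. We allow arbitrary finite outputs, which may be randomized and may differ between the parties. Under a standard cryptographic assumption, fairness is equivalent to one rank identity. The only obstruction is that the functionality lets the parties fairly sample two correlated bits. We extend the characterization to deterministic functions of polynomial size, and to a constant number of parties of whom half are corrupt. We also show that the millionaires' problem on $\kappa$-bit integers has no fair protocol.

## 1. Introduction

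A protocol is *completely fair*, or *fully secure*, if it emulates a trusted party that always delivers both outputs. We call a functionality *fair* if it has such a protocol.

### Previous results

Cleve [Cle86] proved that coin tossing, and hence XOR, is not fair. Gordon, Hazay, Katz and Lindell [GHKL11] showed that some nontrivial functions are fair, including the millionaires' problem on a polynomial-size domain. They asked for a characterization.

Asharov, Lindell and Rabin [ALR13] identified the Boolean functions that imply coin tossing. Agrawal and Prabhakaran [AP13] ruled out fair sampling of correlated outputs. Makriyannis [Mak14] enlarged the class known to be unfair, and Asharov [Ash14] enlarged the class known to be fair.

To our knowledge, the best previous results are the following.

- Asharov, Beimel, Makriyannis and Omri [ABMO15] settled the case of a fixed finite domain and **one common output bit**. Such a function is fair exactly when the all-zero or all-one vector lies in the affine span of the rows or of the columns of its matrix. They extended this to a constant number of parties with half corrupt. Already for two different output bits, their necessary and sufficient conditions do not meet.
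- Daza and Makriyannis [DM17] treated general finite functionalities. They showed how to turn certain constant-round protocols with limited security into fair ones, and they state that the characterization remains open.

### New results

A functionality $f$ takes inputs $x\in X$ from Alice and $y\in Y$ from Bob. With probability $f(a,b\mid x,y)$ it gives $a\in A$ to Alice and $b\in B$ to Bob. All four sets are finite, and the probabilities are rational. Write $f_A,f_B$ for the marginals, and put

$$p_x(a)=\frac1{|Y|}\sum_y f_A(a\mid x,y),\qquad q_y(b)=\frac1{|X|}\sum_x f_B(b\mid x,y).$$

Let $U=\{(x,a):p_x(a)>0\}$ and $V=\{(y,b):q_y(b)>0\}$. Define $M\in\mathbb R^{U\times V}$, $P\in\mathbb R^{U\times Y}$ and $Q\in\mathbb R^{X\times V}$ by

$$M[(x,a),(y,b)]=f(a,b\mid x,y),$$
$$P[(x,a),y']=f_A(a\mid x,y'),\qquad Q[x',(y,b)]=f_B(b\mid x',y).$$

As in the earlier work, our protocols assume enhanced trapdoor permutations. Our impossibility results are unconditional.

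**Theorem 1.** *For every fixed finite $f$, the following are equivalent.*

1. *$f$ is fair.*
2. *$\phi^{\mathsf T}M\psi=0$ whenever $\phi^{\mathsf T}P=0$ and $Q\psi=0$.*
3. *$M=PS+TQ$ for some real matrices $S,T$.*
4. $\operatorname{rank}\begin{pmatrix}M&P\\Q&0\end{pmatrix}=\operatorname{rank}P+\operatorname{rank}Q$.

*If they hold, $\ell$ messages suffice for security error $2^{-\Omega(\ell)}$. Otherwise, every $\ell$-message protocol has error $\Omega(1/\ell)$.*

In particular, fairness is decidable in polynomial time from the table of $f$. Error $O(1/\ell)$ is achievable for every finite $f$ [GK10], so the last bound is tight.

Condition 2 has a simple meaning. Suppose it fails, and scale $\phi,\psi$ into $[-1,1]$. Let the parties call $f$ on uniform inputs and output random signs with means $\phi(x,a)$ and $\psi(y,b)$. An honest party's sign is unbiased whatever the other party does, yet two honest signs are correlated. This is fair sampling, so the necessity of condition 2 is essentially known [AP13, Mak14, DM17]. **The main new result is its sufficiency.**

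For growing domains we need a quantitative condition. For $E\in\mathbb R^{U\times V}$, let

$$\|E\|=\max_{x,y}\sum_{a,b}\big|E[(x,a),(y,b)]\big|.$$

For an integer $\Lambda\ge1$, a *$(\Lambda,\eta)$-split* of $f$ is a pair $S,T$ with entries in $[-\Lambda,\Lambda]$ and $\|M-PS-TQ\|\le\eta$. Let $m=\max(|X|,|Y|,|A|,|B|)$, and let $\mu$ be the least positive value among all $p_x(a)$ and $q_y(b)$. For deterministic $f$ we have $\mu\ge1/m$.

**Theorem 2.** *Let $f=(f_\kappa)$ depend on the security parameter $\kappa$. Suppose its full table is computable in time $\mathrm{poly}(\kappa)$ and $1/\mu\le\mathrm{poly}(\kappa)$; the latter is automatic for deterministic $f$. Then $f$ is fair if and only if it has $(\Lambda,\eta)$-splits with $\Lambda$ polynomial and $\eta$ negligible.*

The size restriction cannot be dropped. Let $\mathrm{GT}_L$ give both parties the bit $[x>y]$, for $x,y\in\{0,\dots,L-1\}$.

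**Theorem 3.** *$\mathrm{GT}_L$ has a $(1,0)$-split, but every fair protocol for $\mathrm{GT}_{L(\kappa)}$ has at least $L(\kappa)-1$ messages for all large $\kappa$. In particular, $\mathrm{GT}_{2^\kappa}$ is not fair.*

So the $O(L)$-round protocol of [GHKL11] is optimal up to a constant factor.

**Theorem 4.** *A fixed finite functionality of $2t$ parties, who have private channels and broadcast, can be computed with full security against $t$ corruptions if and only if every partition into two sets of size $t$ induces a two-party functionality satisfying the conditions of Theorem 1.*

### Method

Our approach comes from the classification of generalized Santha–Vazirani sources by Beigi, Bogdanov, Etesami and Guo [BBEG17]. In such a source, an adversary chooses which of several dice is rolled. We use two of their ideas.

The first is to study the *kernel*, the space of functions with mean zero under every die, through duality: whatever annihilates the kernel is a signed combination of dice. Here the faces are one party's input–output pairs and the dice are the other party's inputs. There are two kernels, whose elements correspond to the "locking strategies" of [DM17]. Duality turns condition 2 into the signed identity in condition 3.

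The second is to scale each step by the remaining distance to the boundary. Signed updates then preserve positivity and still converge exponentially. We apply this to the joint law of the two parties' backup outputs, using the hidden geometric switching round of [GHKL11].

The resulting protocol has a new feature: **the decoy outputs issued before the switch are slightly correlated across the parties**. This correlation cancels the advantage of the party who learns its output first.

## 2. Model and tools

We use the standard stand-alone definition. The parties run in time polynomial in $\kappa$, have no trusted setup, and send $\ell(\kappa)$ alternating messages. An honest party produces an output even if the other falls silent.

In the ideal world, a simulator chooses the corrupt party's input, with invalid inputs replaced by a default. A trusted party then evaluates $f$ once and delivers both outputs.

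A protocol is *$\varepsilon$-secure*, or has *error* $\varepsilon$, if the following holds. For every efficient malicious adversary corrupting at most one party, there is an expected polynomial-time simulator such that no efficient nonuniform test distinguishes the real and ideal joint outputs with advantage above $\varepsilon+\mathrm{negl}(\kappa)$. The bound is uniform over inputs and auxiliary inputs. *Fair* means $0$-secure.

We use two published results.

- Given enhanced trapdoor permutations, every efficient two-party functionality has a constant-round protocol that is *secure with abort* [Lin03]. In this notion the adversary may see its output and then deny the honest party its output.
- An ideal call to a functionality may be replaced by a secure protocol for it [Can00].

Rational distributions are sampled up to negligible error, which we do not mention again.

## 3. Linear algebra

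**Lemma 5.** *Conditions 2, 3 and 4 of Theorem 1 are equivalent.*

*Proof.* Let $\Pi$ and $\Pi'$ be the orthogonal projections onto the column space of $P$ and the row space of $Q$. Put $N=(I-\Pi)M(I-\Pi')$. Condition 2 says that $N=0$. We have

$$M=\Pi M+(I-\Pi)M\Pi'+N,$$

where the first term has the form $PS$ and the second has the form $TQ$. So 2 implies 3, and the converse is immediate.

Block row and column operations replace $M$ by $N$ in the matrix of condition 4. The columns of $N$ are orthogonal to those of $P$, and its rows are orthogonal to those of $Q$. The rank is therefore $\operatorname{rank}N+\operatorname{rank}P+\operatorname{rank}Q$. ∎

Next we normalize a split. Define

$$G[(x,a),(y,b)]=f_A(a\mid x,y)\,q_y(b).$$

This is the joint law of Alice's true output and an independent decoy for Bob.

**Lemma 6.** *From a $(\Lambda,\eta)$-split one can efficiently compute $S,T$ such that:*

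- *(i) $\|M-G-PS-TQ\|\le4\eta$;*
- *(ii) all the sums $\sum_{y'}S[y',(y,b)]$, $\ \sum_bS[y',(y,b)]$ and $\sum_{x'}T[(x,a),x']$ vanish;*
- *(iii) $|S[y',(y,b)]|\le\frac{4\Lambda}{\mu}q_y(b)$ and $|T[(x,a),x']|\le\frac{4\Lambda}{\mu}p_x(a)$.*

*Proof.* Write $M=PS_0+T_0Q+E$ with $\|E\|\le\eta$. Define matrices $H$ and $J$ by their action on columns $g\in\mathbb R^U$ and rows $h\in\mathbb R^V$:

$$(Hg)(x,a)=g(x,a)-\frac{p_x(a)}{|X|}\sum_{u\in U}g(u),$$
$$(hJ)(y,b)=h(y,b)-q_y(b)\sum_{b'}h(y,b').$$

Let $Z_X=I-\mathbf 1\mathbf 1^{\mathsf T}/|X|$, and define $Z_Y$ likewise. The definitions give

$$HP=PZ_Y,\qquad QJ=Z_XQ,\qquad MJ=M-G.$$

Column $(y,b)$ of $M-G$ sums to $\sum_xf_B(b\mid x,y)-|X|q_y(b)=0$. Hence $HMJ=M-G$, that is,

$$M-G=P\,(Z_YS_0J)+(HT_0Z_X)\,Q+HEJ.$$

Take $S=Z_YS_0J$ and $T=HT_0Z_X$.

By the triangle inequality, each of $H$ and $J$ at most doubles $\|\cdot\|$. This gives (i). The three sums in (ii) vanish because of the factors $Z_Y$, $J$ and $Z_X$, respectively.

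For (iii), the entries of $Z_YS_0$ are at most $2\Lambda$ in absolute value, and each $q_y$ has at most $1/\mu$ points in its support. Thus

$$|S[y',(y,b)]|\le2\Lambda\big(1+q_y(b)/\mu\big)\le4\Lambda q_y(b)/\mu.$$

The bound on $T$ follows in the same way from $|U|\le|X|/\mu$. ∎

## 4. The protocol

**Proposition 7.** *Suppose the table of $f$ and a rational $(\Lambda,\eta)$-split are computable in polynomial time. Let $\theta=\mu/(4m\Lambda)$. For every efficiently computable $r\le\mathrm{poly}(\kappa)$, there is a protocol for $f$ with $2r+O(1)$ messages and error $\max(2\eta,2^{-\theta r})$.*

### 4.1 Two kinds of decoy

Take $S,T$ from Lemma 6. Put $\alpha=\theta/(1+\theta)$, so that $(1-\alpha)\theta=\alpha$. Define

$$\tau_y(b,y')=\frac{q_y(b)}{|Y|}+\theta S[y',(y,b)],\qquad \sigma_x(a,x')=\frac{p_x(a)}{|X|}-\theta T[(x,a),x'].$$

These are nonnegative by (iii). By (ii) they are probability distributions with the following marginals:

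- under $\tau_y$, the value $b$ has law $q_y$ and $y'$ is uniform;
- under $\sigma_x$, the value $a$ has law $p_x$.

Fix $x,y$, and write $M_{xy}$ for the $(x,y)$ block of $M$, and similarly for other matrices.

A *real decoy* is obtained by drawing $(b,y')\sim\tau_y$ and then $a\sim f_A(\cdot\mid x,y')$. The law of $(a,b)$ is

$$R=p_x\otimes q_y+\theta(PS)_{xy}.$$

Its $a$-marginal is $p_x$, because $y'$ is uniform.

A *simulated decoy* is obtained by drawing $(a,x')\sim\sigma_x$ and then $b\sim f_B(\cdot\mid x',y)$. The law of $(a,b)$ is

$$R'=p_x\otimes q_y-\theta(TQ)_{xy}.$$

The central relation follows from (i):

$$\Big\|\big[(1-\alpha)R'+\alpha M_{xy}\big]-\big[(1-\alpha)R+\alpha G_{xy}\big]\Big\|_1=\alpha\big\|(M-G-PS-TQ)_{xy}\big\|_1\le4\alpha\eta.\tag{1}$$

### 4.2 The dealer and the exchange

On inputs $x,y$, a *dealer* samples backup outputs as follows, using fresh randomness in each draw.

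1. Draw $K\ge1$ with $\Pr[K=k]=\alpha(1-\alpha)^{k-1}$. Draw $(a^*,b^*)\sim f(\cdot,\cdot\mid x,y)$.
2. Draw $y_0$ uniformly and $a_0\sim f_A(\cdot\mid x,y_0)$.
3. For $1\le i<K$, draw $(b_{i-1},y_i)\sim\tau_y$ and $a_i\sim f_A(\cdot\mid x,y_i)$. Thus $(a_i,b_{i-1})$ is a real decoy.
4. Draw $b_{K-1}\sim q_y$.
5. For $i\ge K$, set $a_i=a^*$ and $b_i=b^*$.

Only indices up to $r$ are needed, so this takes polynomial time.

The dealer gives $a_0$ to Alice and $b_0$ to Bob. It splits each of $a_1,b_1,\dots,a_r,b_r$ into two XOR shares, one per party. Bob's share of $a_i$ and Alice's share of $b_i$ carry one-time authentication tags with forgery probability at most $2^{-\kappa}$. The other party holds the key.

The protocol has two phases.

**Setup.** The parties compute the dealer with security with abort. If this aborts, an honest Alice outputs a fresh sample from $p_x$, and an honest Bob outputs one from $q_y$.

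**Exchange.** For $i=1,\dots,r$, Bob sends his tagged share of $a_i$, and then Alice sends her tagged share of $b_i$. A party halts at a missing or invalid message, or at the end. It outputs the last backup it has learned.

### 4.3 Proof of Proposition 7

Two honest parties output $(a^*,b^*)$ unless $K>r$. That event has probability $(1+\theta)^{-r}\le2^{-\theta r}$, since $\theta\le1$.

By composition, we may treat the setup as an ideal call. The simulator reads the corrupt party's input to this call. It hands the adversary uniform shares, fresh keys, tags, and the initial backup described below. It can later make any chosen value appear as a backup by sending the matching share with a correct tag.

If the adversary aborts the setup, the simulator submits a uniform input. This gives the honest party the correct output law.

Except with negligible probability, altering a message has the same effect as stopping. Fix the adversary's coins, shares, keys and tags, which are independent of the backups. The adversary is then just a rule for when to stop, as a function of the backups it has seen.

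**Corrupt Bob.** Let $y$ be his input to the dealer. He sees $b_0,\dots,b_j$ for an adaptively chosen $j\le r$, and Alice outputs $a_j$.

The simulator samples $K$, $y_0,\dots,y_{K-1}$ and $b_0,\dots,b_{K-1}$ exactly as the dealer does. This does not require $x$. It shows the $b_i$ in order.

- If the execution ends at $j<K$, it submits $y_j$. Given everything sampled, Alice's output has law $f_A(\cdot\mid x,y_j)$, as does $a_j$ in the real execution.
- If $b_K$ has to be shown, it submits $y$, receives $b^*$, and shows $b^*$ from then on. Alice outputs $a^*$ in both worlds.

The two distributions are identical.

**Corrupt Alice.** Let $x$ be her input to the dealer. The value $a_0\sim p_x$ is independent of all other backups, so the simulator samples it and we condition on it.

Either Alice stops after seeing $a_1,\dots,a_j$ with $1\le j\le r$, and Bob outputs $b_{j-1}$, or she never stops and Bob outputs $b_r$. Call the last case $j=r+1$.

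The simulator samples $K$. In each round $i<K$ it draws a fresh pair $(a_i,x_i)\sim\sigma_x$ and shows $a_i$.

- If Alice stops in a round $i<K$, it submits $x_i$.
- If $a_K$ has to be shown, it submits $x$, receives $a^*$, and shows $a^*$ from then on.
- If $K>r$ and Alice never stops, it submits a uniform input.

Let $\rho_j$ and $\rho'_j$ be the real and ideal joint laws of Alice's observed backups and Bob's output, when she stops at the *fixed* time $j$. Under an adaptive rule, the probability of an outcome with stopping time $j$ is its probability under $\rho_j$ or $\rho'_j$, multiplied by the indicator that the rule stops at $j$ on that sequence. The statistical distance between the two worlds is therefore at most

$$\frac12\sum_{j=1}^{r+1}\|\rho_j-\rho'_j\|_1.$$

We compare $\rho_j$ and $\rho'_j$ by conditioning on $K$, which has the same law in both worlds.

*Case $K=k<j$.* In both worlds Alice sees $k-1$ independent samples from $p_x$, followed by copies of $a^*$, and Bob outputs $b^*$. The pair $(a^*,b^*)$ is independent of the earlier samples. The laws agree.

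*Case $K\ge j=r+1$.* In both worlds Alice sees $r$ independent samples from $p_x$, and Bob outputs an independent sample from $q_y$. The laws agree.

*Case $K\ge j$ with $j\le r$.* This event has probability $(1-\alpha)^{j-1}$, and conditionally on it $K=j$ has probability $\alpha$. In both worlds $a_1,\dots,a_{j-1}$ are independent samples from $p_x$, and are independent of the pair formed by $a_j$ and Bob's output. That pair has law $(1-\alpha)R+\alpha G_{xy}$ in the real world and $(1-\alpha)R'+\alpha M_{xy}$ in the ideal world.

By (1), the statistical distance is at most

$$\frac12\sum_{j\ge1}(1-\alpha)^{j-1}\cdot4\alpha\eta=2\eta.\qquad∎$$

## 5. The converse, and proofs of Theorems 1 and 2

We use Cleve's backup outputs. Consider an honest execution of an arbitrary $\ell$-message protocol. Let $a^k$ be Alice's output if she receives Bob's messages among the first $k$ messages and nothing later. Define $b^k$ symmetrically. Then:

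- $a^0$ and $b^0$ are independent, and each depends only on its owner's input and coins;
- if Alice sends message $k$, then $a^k=a^{k-1}$, and she can compute this value before sending;
- the symmetric statement holds for Bob.

Suppose the protocol is $\varepsilon$-secure. The parameters of each attack below can be supplied as auxiliary input to a single adversary for each party. So one bound $\delta=\varepsilon+\mathrm{negl}(\kappa)$ applies to all the differences between real and ideal probabilities that we use.

**Proposition 8.** *If $f$ has an $\varepsilon$-secure $\ell$-message protocol, then it has an $\big(\ell+1,\ 2m^2(\ell+1)\delta\big)$-split.*

*Proof.* Let $W_k[(x,a),(y,b)]=\Pr[a^k=a,\ b^k=b]$ on inputs $x,y$.

Fix an attack by Alice, including her input. Her simulator submits an input from some distribution $s$ on $X$ that does not depend on $y$. Hence Bob's real output probabilities, viewed as a row indexed by $(y,b)$, are entrywise within $\delta$ of $sQ$.

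Suppose Alice sends message $k$, and fix $(x,a)\in U$. Consider two attacks, both of which run honestly on $x$ until message $k$ is due.

- In the first, she falls silent.
- In the second, she sends message $k$ exactly when $a^k=a$, and then falls silent.

The second attack changes the probability that Bob outputs $b$, relative to the first, by

$$\Pr[a^k=a,\ b^k=b]-\Pr[a^k=a,\ b^{k-1}=b]=(W_k-W_{k-1})[(x,a),(y,b)].$$

So row $(x,a)$ of $W_k-W_{k-1}$ is within $2\delta$ of $(s'-s)Q$ for two distributions $s,s'$. Collecting the rows, $W_k-W_{k-1}$ is entrywise within $2\delta$ of $T_kQ$, where $T_k$ has entries in $[-1,1]$.

If Bob sends message $k$, the symmetric argument gives a term $PS_k$ instead.

The attack in which Alice never speaks shows that the law of $b^0$ is within $\delta$ of some $sQ$. By independence, $W_0$ is within $\delta$ of $T_0Q$, where $T_0[(x,a),x']=\Pr[a^0=a\mid x]\,s(x')$.

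Finally, $W_\ell$ is within $\delta$ of $M$ by correctness. Telescoping gives $S,T$ with entries at most $\ell+1$ in absolute value, and entrywise error at most $2(\ell+1)\delta$. Each block has at most $m^2$ entries. ∎

**Proof of Theorem 1.** Conditions 2–4 are equivalent by Lemma 5.

If they hold, the rational linear system in condition 3 has a rational solution. Proposition 7 then applies with $\eta=0$ and constant $\theta>0$. This gives error $2^{-\Omega(\ell)}$, and taking $r=\kappa$ gives a fair protocol.

If they fail, choose $\phi,\psi$ with entries in $[-1,1]$ such that $\phi^{\mathsf T}P=0$, $Q\psi=0$ and $\gamma=|\phi^{\mathsf T}M\psi|>0$. For the split from Proposition 8,

$$\gamma=\big|\phi^{\mathsf T}(M-PS-TQ)\psi\big|\le2m^4(\ell+1)\delta.$$

Since $\ell$ is polynomially bounded, $\varepsilon=\Omega(1/\ell)$. ∎

**Proof of Theorem 2.** Necessity is Proposition 8 with $\varepsilon=0$.

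For sufficiency, fix the polynomial $\Lambda$. Minimizing $\|M-PS-TQ\|$ over matrices with entries in $[-\Lambda,\Lambda]$ is a linear program of polynomial size. So a rational split with negligible $\eta$ can be found in polynomial time. Apply Proposition 7 with $r=\lceil\kappa/\theta\rceil$. ∎

Theorem 1 takes a compact form in the case where [ABMO15] left a gap.

**Corollary 9.** *Suppose $a,b\in\{0,1\}$. Let $F_A,F_B,F_{AB}$ be the $X\times Y$ matrices of $\Pr[a=1]$, $\Pr[b=1]$ and $\Pr[a=b=1]$. Then $f$ is fair if and only if*

$$u^{\mathsf T}F_{AB}\,v=cd\quad\text{whenever}\quad u^{\mathsf T}F_A=c\mathbf 1^{\mathsf T}\ \text{ and }\ F_Bv=d\mathbf 1.$$

*Proof.* Write $\phi(x,a)=s_x+u_xa$ and $\psi(y,b)=t_y+v_yb$, and put $c=-\sum_xs_x$ and $d=-\sum_yt_y$. The kernel equations become $u^{\mathsf T}F_A=c\mathbf 1^{\mathsf T}$ and $F_Bv=d\mathbf 1$. Given these, expanding yields $\phi^{\mathsf T}M\psi=u^{\mathsf T}F_{AB}v-cd$. ∎

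**Example.** We recall the following deterministic function as a case left undecided in [DM17]:

$$F_A=\begin{pmatrix}1&1&1&1&0\\0&1&0&1&1\\1&1&1&1&1\\0&0&1&0&1\\1&0&0&0&1\end{pmatrix},\qquad F_B=\begin{pmatrix}1&1&0&0&0\\1&0&0&0&1\\1&0&0&1&0\\0&0&1&1&1\\0&1&0&1&0\end{pmatrix}.$$

The solutions $(u,c)$ are spanned by $(e_3,1)$ and $((2,1,-3,1,1),0)$. The solutions $(v,d)$ are spanned by $((1,1,0,1,1),2)$. For this $v$ we have $F_{AB}v=(2,1,2,1,0)^{\mathsf T}$. Its products with the two vectors $u$ are $2$ and $0$, as required. The function is fair.

## 6. The millionaires' problem: proof of Theorem 3

For the split, take

$$S[y',(y,b)]=[y'=y]\,[b=0],\qquad T[(x,a),x']=[a=1]\big([x'=x]-[x'=0]\big).$$

With $z=[x>y]$, the corresponding entry of $PS+TQ$ is

$$[a=z][b=0]+[a=1]\big([b=z]-[b=0]\big)=[a=z][b=z].$$

For the lower bound, consider a fair protocol, so that $\delta$ is negligible. Suppose $N:=\ell+1\le L-1$. Let $g_k(x,y)=\Pr[a^k=1]$ and $h_k(x,y)=\Pr[b^k=1]$, and put

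$$\Phi_k=\sum_{j=1}^{N}\big(g_k(j,j-1)-g_k(j,j)\big),\qquad \Psi_k=\sum_{j=0}^{N-1}\big(h_k(j+1,j)-h_k(j,j)\big).$$

Let Alice run honestly on input $j$ through message $k$, then fall silent and output $a^k$. Let $s$ be the probability that her simulator submits $j$.

The ideal executions with $y=j-1$ and $y=j$ differ only when it submits $j$. Bob's probability of outputting $1$ therefore drops by exactly $s$ from the first to the second, and the simulator's changes by at most $s$. Hence

$$g_k(j,j-1)-g_k(j,j)\le h_k(j,j-1)-h_k(j,j)+4\delta.$$

Summing over $1\le j\le N$ gives

$$\Phi_k\le\Psi_k+h_k(0,0)-h_k(N,N)+4N\delta\le\Psi_k+1+4N\delta.$$

The same argument for Bob with input $j$, comparing $x=j+1$ with $x=j$, gives $\Psi_k\le\Phi_k+1+4N\delta$.

Initially $\Phi_0=\Psi_0=0$. A message from Alice leaves $\Phi$ unchanged, and a message from Bob leaves $\Psi$ unchanged. So $\max(\Phi_k,\Psi_k)$ grows by at most $1+4N\delta$ per message. Correctness now gives

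$$N(1-2\delta)\le\Phi_\ell\le\ell(1+4N\delta).$$

Thus $\delta\ge1/\big((\ell+1)(4\ell+2)\big)$, which fails for all large $\kappa$. ∎

## 7. Half of the parties corrupt: proof of Theorem 4

The adversary is static and rushing. For necessity, let Alice and Bob each emulate one side of a partition. This gives a fair protocol for the induced functionality.

For sufficiency, we combine Section 4 with the method of sharing backups among subsets from [BOO10, ABMO15]. We use digital signatures, which exist under our assumption, and two published results for networks with broadcast.

- Every efficient functionality can be computed with *identifiable abort* against any number of corruptions. This is security with abort in which an abort publicly names a corrupt party [GMW87, CL17].
- With an honest majority, every efficient functionality can be computed with full security [RB89].

**Setup.** Take $r=\kappa$. The parties compute the following dealer with identifiable abort.

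1. Sample the true output vector $w$ once.
2. For each partition $(C,\bar C)$ with $|C|=t$ and $1\in C$, sample backups as in Section 4.2 from an exact split, using $(a^*,b^*)=(w_C,w_{\bar C})$. For $0\le k\le2r$, put $z^C_k=a_{\lceil k/2\rceil}$ and $z^{\bar C}_k=b_{\lfloor k/2\rfloor}$.
3. For each $k$ and each $t$-set $D$, give every member of $D$ a fresh random pad. Encrypt $z^D_k$ with the XOR of these pads. Let $c_k$ be the list of these ciphertexts over all $D$.
4. Let $c_{2r+1}$ list the outputs $w_i$, each encrypted with a fresh pad given to party $i$.
5. Give $c_0$ to everyone. XOR-share each later $c_k$ among all parties. Share $w$ so that $t+1$ shares determine it and $t$ shares reveal nothing. Sign every share together with its label and owner, and give everyone the verification key.

If the setup aborts, remove the named party. The other $2t-1$ parties have an honest majority, and they compute $f$ with a default input for the removed party.

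**Exchange.** At steps $k=1,\dots,2r+1$, all parties broadcast their signed shares of $c_k$. If every step succeeds, party $i$ outputs $w_i$.

**Recovery.** If step $k$ fails, remove the first offending party. The others run an honest-majority computation on their signed shares of $w$.

- If at least $t+1$ valid shares are submitted, it delivers each participant's coordinate of $w$.
- Otherwise it announces the set $D$ of parties who submitted valid shares. Then $D$ is exactly the honest set, and $|D|=t$. Its members exchange their pads privately and output their coordinates of $z^D_{k-1}$.

**Security.** We treat the subcomputations as ideal calls and discard the negligible event of a forgery.

An aborted setup shows the adversary at most its initial backup, whose law depends only on its own inputs. The simulator samples that value and then uses the trusted party for the fresh computation of $f$.

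Suppose the setup succeeds. The adversary's shares of $w$ reveal nothing. For $k\ge1$, the list $c_k$ is hidden until step $k$. Any ciphertext involving an honest party's pad is uniform. The simulator holds the signing key, so at step $k$ it can choose the honest shares to make any desired plaintext appear.

With fewer than $t$ corruptions, the adversary learns no backup and the honest parties always output their coordinates of $w$. The simulator simply submits the inputs given to the dealer.

With exactly $t$ corruptions, the adversary learns only the backups of its own side of one partition, in the order of Section 4. At each step $k\le2r$ it has three options.

- It continues.
- It forces the second recovery outcome. This is exactly a stop in Section 4.3: an Alice side that has seen $a_j$ leaves the honest side with $b_{j-1}$, and a Bob side that has seen $b_j$ leaves it with $a_j$.
- It forces the first recovery outcome, which delivers the true outputs. Call this *finishing*.

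Reaching step $2r+1$ is also equivalent to finishing, unless $K>r$ for this partition. That event has negligible probability.

Use the simulators of Section 4.3. When the adversary finishes, submit its dealer input if no input has yet been submitted, and give it its true outputs.

For each fixed finishing time, the joint law of the observed backups and $w$ is the same in both worlds. Indeed, the backups before $K$ are independent samples from $p_x$ (or $q_y$), independent of $w$, and the later ones equal the true output. Finishing outcomes therefore add nothing to the statistical distance. Stopping outcomes add nothing by Section 4.3 with $\eta=0$. ∎

## 8. What remains open

We do not characterize fairness for superpolynomial domains, or when more than half of the parties are corrupt. For polynomial-size randomized families in which $1/\mu$ is superpolynomial, we prove only that the split condition is necessary.
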